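\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\title[Continuity of all Lyapunov exponents]{Continuity of all Lyapunov exponents for regular polynomial automorphisms of $\mathbb{C}^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37F80, Secondary: 37D25, 32H50, 32U40}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\rr}{\mathcal{R}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfa}{\mathbf{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\val}[1]{\left\vert#1\right\vert_{\circ}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{prop}{Proposition}[section]
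\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}

\begin{document}

\begin{abstract}
We show that every Lyapunov exponent of the maximal entropy measure of a regular polynomial automorphism of $\cc^k$ depends continuously on the map. The partial sums of the exponents are locally H\"older continuous wherever the spectrum has a gap. The same holds for all polynomial linear cocycles over these maps. An example in $\cc^4$ shows that H\"older continuity can fail when there is no gap.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
Let $f$ be a polynomial automorphism of $\cc^k$, with $d_\pm=\deg(f^{\pm1})\geq2$. It is called \emph{regular}, or a H\'enon--Sibony map, if the indeterminacy sets $I^\pm$ of $f^{\pm1}$ in $\pp^k$ are disjoint \cite{sib}. In this case $d_+^p=d_-^q=:d$ for some integers with $p+q=k$, and $f$ has a unique measure $\mu_f$ of maximal entropy $\log d$. Its Lyapunov exponents, counted with complex multiplicity, satisfy
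$$\chi_1\geq\cdots\geq\chi_p>0>\chi_{p+1}\geq\cdots\geq\chi_k$$
(see \cite{dt1,dt2}). For $k=2$, every automorphism of dynamical degree larger than $1$ is conjugate to a regular one, and Dujardin \cite{du} proved that the two exponents vary continuously in holomorphic families. We extend this theorem to all exponents in all dimensions, and make it quantitative.

\begin{thm}\label{thm:main}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of regular polynomial automorphisms of $\cc^k$ with constant degrees $d_\pm$. Then each of the exponents $\chi_1,\ldots,\chi_k$ is a continuous function of $\lambda$. Moreover $\chi_1+\cdots+\chi_i$ is locally H\"older continuous on the open set $\set{\chi_i>\chi_{i+1}}$.
\end{thm}

In particular the sum of the positive exponents is locally H\"older continuous on all of $\Lambda$, and so is any single exponent on the set where it is simple. No uniform hyperbolicity, domination or irreducibility is assumed.

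The proof uses no special property of the derivative. Fix $k$, $d_\pm$ and integers $m,\delta\geq1$. Let $\mathcal C$ be the set of \emph{polynomial cocycles} $(f,A)$, where $f$ is regular with degrees $d_\pm$, and $A:\cc^k\to GL_m(\cc)$ is a polynomial map of degree $\leq\delta$. We measure distances in $\mathcal C$ by the coefficients of $f$ and $A$. Put $A^n(x)=A(f^{n-1}x)\cdots A(x)$, and let $\chi_1(f,A)\geq\cdots\geq\chi_m(f,A)$ be the exponents of this cocycle relative to $\mu_f$. Theorem \ref{thm:main} follows by taking $A=Df$ in the next result.

\begin{thm}\label{thm:cocycle}\leavevmode
\begin{enumerate}
\item[i.] The functions $\chi_1,\ldots,\chi_m$ are continuous on $\mathcal C$.
\item[ii.] The sum $\chi_1+\cdots+\chi_i$ is locally H\"older continuous on $\set{\chi_i>\chi_{i+1}}$.
\item[iii.] For every $(f_0,A_0)\in\mathcal C$ and $\e>0$ there are $C,c>0$ such that, for all $(f,A)$ in a neighborhood of $(f_0,A_0)$ and all $n\geq1$,
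$$\mu_f\set{\abs{\tfrac1n\log\norm{A^n}-\chi_1(f_0,A_0)}>\e}\leq Ce^{-cn}.$$
\end{enumerate}
\end{thm}

The gap condition in Theorem \ref{thm:main} cannot be dropped.

\begin{thm}\label{thm:example}
There are a holomorphic family $(f_{t,\e})$ of regular automorphisms of $\cc^4$, parameterized by $t\in\cc^*$ and $\abs\e<1$, and constants $t_0,c>0$, such that for small $\e>0$
$$\max_{\abs t=t_0}\big(\chi_1(f_{t,\e})-\chi_1(f_{t,0})\big)\geq\frac c{\log(1/\e)}.$$
In particular $\chi_1$ is not locally H\"older continuous in this family.
\end{thm}

We do not determine the optimal modulus of continuity at parameters where exponents collide, and our H\"older exponents are not explicit.

\subsection{Previous results}
In $\cc^2$, Bedford and Smillie \cite{bs3} showed that $\chi_1$ is plurisubharmonic (psh), hence upper semicontinuous. Dujardin obtained lower semicontinuity from their formula for $\chi_1$ in terms of unstable critical points \cite{bs5}. His argument depends on the laminar structure of currents in dimension 2, and gives no modulus of continuity. The growth of $\chi_1$ along diverging families was studied recently in \cite{cd}.

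Other continuity results for derivative cocycles mostly concern sums of exponents. Pham \cite{pham} treats the sum of all exponents of polynomial-like maps. For $C^\infty$ diffeomorphisms, Burguet, Liao and Tong \cite{blt}, extending work on surfaces \cite{bcs}, treat the sum of the positive exponents when the entropy exceeds the second largest growth rate of the exterior powers of the derivative.

Individual exponents are delicate even for products of independent random matrices. There, continuity was proved under an irreducibility assumption by Furstenberg and Kifer \cite{fk}, for $2\times2$ matrices by Bocker and Viana \cite{bv}, and in general by Avila, Eskin and Viana \cite{aev}. For H\"older estimates see \cite{lp,dk,tv,bar}. Over uniformly hyperbolic systems, continuity holds for $2\times2$ cocycles with continuously varying holonomies \cite{bbb}, and it can fail for general H\"older cocycles \cite{bv}. In our setting neither holonomies nor uniform hyperbolicity are available.

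\subsection{Methods}
We prove \emph{iii} first. The other two assertions follow by an elementary form of the avalanche principle, as in \cite{gs,dk}. The proof of \emph{iii} has three parts.

First, large deviations near $(f,A)$ are controlled by the invariant closed lifts of the Green current $T^-$ to $\cc^k\times\pp^{m-1}$. We call these lifts \emph{states}. They play the role of the stationary measures of \cite{fk} and the $u$-states of \cite{bov}. Lifts of Green currents to Grassmann bundles appear in \cite{ds2}.

Second, a state which does not realize the top exponent produces an invariant \emph{algebraic} subbundle with smaller exponents. This comes from a counting argument. It combines the comparison between the diagonal and the product used by Dinh \cite{dinh}, balanced projective embeddings \cite{bly}, and Gromov's use of Lelong's volume bound \cite{gr}.

Third, given a convergent sequence of cocycles, we change coordinates by rational matrices of bounded degree so that the new limit has no such subbundle. The coefficients of these matrices are in general unbounded. This step is modeled on the modifications of lattices of Ribet \cite{ribet} and Langton \cite{langton}. The process terminates because of a bound on the degree of almost invariant subbundles, whose proof is in the spirit of the low degree test of \cite{ps}.

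\subsection{Outline}
Theorem \ref{thm:cocycle} is proved in Section \ref{sec:main}, where the three parts above occupy \S\ref{subs:ld}, \S\ref{subs:state} and \S\ref{subs:lattice}. Theorem \ref{thm:example} is proved in Section \ref{sec:example}.

\section{Proof of Theorem \ref{thm:cocycle}}\label{sec:main}

\subsection{Basics}\label{subs:basics}
For the following facts see \cite{sib} and the summary in \cite[\S1]{ds2}. Positivity of currents is meant in the strong sense. We put $\rho=\frac12\log(1+\abs x^2)$ and normalize $dd^c$ so that $\omega_0=dd^c\rho$ is the Fubini--Study form of mass $1$.

We have $\dim I^+=q-1$ and $\dim I^-=p-1$, and $f^{\pm1}$ maps the hyperplane at infinity, minus $I^\pm$, onto $I^\mp$. The Green functions $G^\pm=\lim d_\pm^{-n}\rho\circ f^{\pm n}$ are continuous, nonnegative and psh, and
\begin{equation}\label{eq:green}
G^\pm\circ f^{\pm1}=d_\pm G^\pm,\qquad\max(G^+,G^-)=\rho+O(1).
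\end{equation}
The currents $T^+=(dd^cG^+)^p$ and $T^-=(dd^cG^-)^q$ have mass $1$, are supported in $K^\pm=\set{G^\pm=0}$, and satisfy $f^*T^+=d\,T^+$ and $f_*T^-=d\,T^-$ (multiplication by the integer $d$). The measure $\mu=\mu_f$ equals $T^+\wedge T^-$ and is mixing. Psh functions are $\mu$-integrable, and neither $\mu$ nor $T^\pm$ charges a proper subvariety. By a theorem of Dinh and Sibony (\cite{ds1}, restated as \cite[Th. 4.1]{ds2}), \emph{$T^-$ is the only positive closed current of bidimension $(p,p)$ and mass $1$ in $\pp^k$ with support in $\overline{K^-}$.}

These objects depend uniformly on $f$. Indeed the coefficients of $f^{-1}$ are rational functions of those of $f$, with powers of the Jacobian as denominators. So there are arbitrarily small neighborhoods $U$ of $I^+(f)$ such that $g^{-1}(U)\subset U$ for all $g$ close to $f$. On $\pp^k\setminus U$ we have
$$G^+_g-\rho=\sum_{n\geq0}d_+^{-n}\,(d_+^{-1}\rho\circ g-\rho)\circ g^n,$$
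and the $n^{\rm th}$ term is $O(d_+^{-n})$, with Lipschitz constant $O(C^n)$ in $(g,x)$. The same applies to $G^-$. Hence $G^\pm_g(x)$ is locally H\"older continuous in $(g,x)$, and the $O(1)$ in \eqref{eq:green} is locally uniform in $f$.

By \cite{dns}, a Monge--Amp\`ere measure with H\"older potentials integrates $e^{-au}$ locally, for some $a>0$, uniformly for $u$ in a compact family of psh functions. The constants depend on the potentials only through their H\"older exponents and norms. Thus, for polynomial maps $v$ of bounded degree whose coefficient vector has norm $1$, and for $g$ close to $f$,
\begin{equation}\label{eq:moderate}
\int\abs v^{-a}d\mu_g\leq C.
\end{equation}

We choose generic linear coordinates $x=(z,w)\in\cc^p\times\cc^q$, so that the closure of $\set{w=0}$ avoids $I^+$ and that of $\set{z=0}$ avoids $I^-$. Then the part of degree $d_+^n$ of $z\circ f^n$ has no zero on $\set{w=0}\setminus\set0$. So for fixed $n$ and bounded $w$,
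\begin{equation}\label{eq:proper}
\abs{z\circ f^n(z,w)}\geq c\abs z^{d_+^n}-C,
\end{equation}
and symmetrically for $w\circ f^{-n}$. Since escaping forward orbits tend to $I^-$, $G^+$ is the locally uniform limit of $\frac12d_+^{-n}\log(1+\abs{z\circ f^n}^2)$. These functions factor through $\cc^p$, so
\begin{equation}\label{eq:nilpotent}
(dd^cG^+)^{p+1}\wedge T=0\quad\text{for every positive closed current }T.
\end{equation}

Finally we recall the comparison principle. Let $T$ be positive and closed of bidimension $(r,r)$ in $\cc^k$, and let $u_i,v_i$ be continuous psh functions with $v_i\to+\infty$ at infinity and $u_i\leq v_i+O(1)$. Then
\begin{equation}\label{eq:comparison}
\int T\wedge dd^cu_1\wedge\cdots\wedge dd^cu_r\leq\int T\wedge dd^cv_1\wedge\cdots\wedge dd^cv_r.
\end{equation}
To see this, apply Stokes' Theorem to $\max(u_i,(1+\e)v_i-C)$, and let $C\to\infty$, then $\e\to0$.

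\subsection{Preparation}
We check that \emph{iii} implies \emph{i} and \emph{ii}. By \emph{iii}, $\abs{\chi_1(f,A)-\chi_1(f_0,A_0)}\leq\e$ near $(f_0,A_0)$. The top exponent of $\wedge^iA$ is $\chi_1+\cdots+\chi_i$, so \emph{i} follows. For the same reason it is enough to prove \emph{ii} for $i=1$.

Assume that $\chi_1>\chi_2$ at $(f_0,A_0)$. For a matrix $B$ put $\tau(B)=\norm{\wedge^2B}/\norm B^2\leq1$. Applying \emph{iii} to $A$ and $\wedge^2A$ gives $\int\tau(A^n)d\mu_f\leq Ce^{-cn}$ near $(f_0,A_0)$. For $P,Q$ in a compact subset of $GL_m(\cc)$, the function
$$B\longmapsto\log\frac{\norm{QBP}\norm B}{\norm{QB}\norm{BP}}$$
is homogeneous of degree $0$, uniformly Lipschitz on the unit sphere, and zero on matrices of rank $1$. Hence it is $O(\tau(B))$. Take $P=A(x)$, $B=A^n(fx)$ and $Q=A(f^{n+1}x)$, and integrate. With $a_n=\int\log\norm{A^n}d\mu_f$ we get $\abs{a_{n+2}-2a_{n+1}+a_n}\leq Ce^{-cn}$. As $a_n/n\to\chi_1$,
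\begin{equation}\label{eq:rate}
\abs{a_{n+1}-a_n-\chi_1}\leq Ce^{-cn}\quad\text{near }(f_0,A_0).
\end{equation}

Fix a ball containing the supports of the nearby measures $\mu_f$. Composing $f$ with the retraction onto this ball, we extend $\log\norm{A^n(x)}$ from these supports to a function which is $e^{Cn}$-Lipschitz in $(f,A,x)$. By Stokes' Theorem, $\abs{\int u\,d(\mu_f-\mu_g)}$ is bounded by $C\norm u_{C^2}$ times the uniform distance between the Green functions on a larger ball. After smoothing, it follows that $a_n$ is H\"older continuous in $(f,A)$, with a fixed exponent and constant $e^{Cn}$. Choosing $n$ in \eqref{eq:rate} to be a small multiple of $\abs{\log\dist((f,A),(f',A'))}$ gives \emph{ii}.

\subsection{States and large deviations}\label{subs:ld}
Let $X=\cc^k\times\pp^{m-1}$, with first projection $\pi$. Let $\omega_1$ be the Fubini--Study form of $\pp^{m-1}$, and $\omega=\omega_0+\omega_1$. We also write $G^+$ and $T^+$ for their pull-backs to $X$. A cocycle induces the automorphism $F(x,[v])=(f(x),[A(x)v])$ of $X$. The sets
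$$X_R=\pi^{-1}\big(K^-\cap\set{G^+<R}\big)$$
are relatively compact, and $F^{-1}(X_R)=X_{R/d_+}$. We have
\begin{equation}\label{eq:psi}
(F^i)^*\omega=\omega_1+dd^c\psi_i,\qquad\psi_i=\rho\circ f^i+\log\frac{\abs{A^iv}}{\abs v},\qquad\abs{\psi_i}\leq Cd_+^i\text{ on }X_1.
\end{equation}
The bound follows from \eqref{eq:green}, since $A$ and $A^{-1}$ are polynomial. All constants in this paragraph are locally uniform in $(f,A)$.

We will use a weighted Chern--Levine--Nirenberg inequality.

\begin{lem}\label{lem:cln}
Let $S$ be a positive closed current of bidimension $(p,p)$ supported in $\pi^{-1}(K^-)$. Let $\Omega\geq\omega$ be a smooth closed form, and $h>0$ a smooth function with $dh\wedge d^ch\leq h^2\Omega$ and $\pm dd^ch\leq h\Omega$ on $X_R$. If $u_1,\ldots,u_r$ are continuous $\omega$-psh functions with $\abs{u_i}\leq1$ on $X_R$, and $R'<R$, then
$$\int_{X_{R'}}hS\wedge\Omega^{p-r}\wedge\bigwedge_{i=1}^r(\omega+dd^cu_i)\leq C_{R,R'}\int_{X_R}hS\wedge\Omega^p.$$
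\end{lem}

\begin{proof}
For a cut-off function $\theta$, the Cauchy--Schwarz inequality gives $\pm dd^c(\theta h)\leq Ch\Omega$. So an integration by parts replaces one factor $\omega+dd^cu_i$ by $C\Omega$, on a slightly larger set. Repeat this $r$ times.
\end{proof}

\begin{defi}
A \emph{state} of $(f,A)$ is a positive closed current $S$ of bidimension $(p,p)$ in $X$, supported in $\pi^{-1}(K^-)$, such that $d^{-1}F_*S=S$ and $\mu_S:=S\wedge T^+$ is a probability measure. Its \emph{exponent} is
$$\chi(S)=\int\log\frac{\abs{A(x)v}}{\abs v}\,d\mu_S.$$
\end{defi}

\begin{lem}\label{lem:state}
A state $S$ extends to a positive closed current in $\pp^k\times\pp^{m-1}$, and $\pi_*S=T^-$. The measure $\mu_S$ is $F$-invariant and projects to $\mu$. In particular $\chi(S)\leq\chi_1(f,A)$.
\end{lem}

\begin{proof}
By \eqref{eq:psi} and Lemma \ref{lem:cln} with $h=1$,
$$\int_{X_{d_+^i/2}}S\wedge\omega^p=d^{-i}\int_{X_{1/2}}S\wedge(\omega_1+dd^c\psi_i)^p\leq C$$
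for all $i$. So $S$ has finite mass, and its trivial extension is closed by the Skoda--El Mir Theorem. By the Dinh--Sibony Theorem, $\pi_*S$ is a multiple of $T^-$, and the normalization of $\mu_S$ makes this multiple $1$. The rest follows.
\end{proof}

\begin{prop}\label{prop:ld}
Let $(f_j,A_j)\to(f,A)$ in $\mathcal C$. Let $v_j\not\equiv0$ be polynomial vectors and $H_j\to H$ polynomial matrices, all of bounded degree, with $(H_j\circ f_j^n)A_j^nv_j\equiv0$ for all $n\geq0$. Let $s=\pm1$ and $\gamma\in\mathbb R$. Assume that $s\chi(S)<\gamma$ for every state $S$ of $(f,A)$ supported in $\set{H(x)v=0}$. Then there are $\eta,C>0$ such that for all large $j$ and all $n$,
$$\int\bigg(\frac{|A_j^nv_j|}{\abs{v_j}}\bigg)^{s\eta}d\mu_{f_j}\leq Ce^{\eta\gamma n}.$$
\end{prop}

By Jensen's inequality, the conclusion then holds for every smaller $\eta$.

\begin{proof}
In Steps 1 and 2 we work with the $j^{\rm th}$ cocycle and omit the index. The constants do not depend on $j$, $n$ or $\eta$.

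\medskip
\noindent{\bf Step 1: weighted currents.} Lift $T^-$ to the graph of $[v]$ over $\set{v\neq0}$. By \eqref{eq:comparison}, applied to $\rho+\max(\log\abs v,-t)$ with $t\to\infty$, this lift has mass at most $(1+\deg v)^p$. Its trivial extension $S_0$ to $X$ is therefore closed. We have $\pi_*S_0=T^-$, so $S_0\wedge T^+$ is the lift of $\mu$ to the graph.

Let $\varphi(x,[u])=s\log(\abs{A(x)u}/\abs u)$. For small $\eta>0$ put
$$S_n=d^{-n}F^n_*S_0,\qquad h_n=\exp\Big(\eta\sum_{i=1}^n\varphi\circ F^{-i}\Big),\qquad\Omega_n=\sum_{i=0}^n(i+1)^2(F^{-i})^*\omega.$$
Then $Z_n=\int h_nS_n\wedge T^+$ is the integral to be estimated, and $Z_{n+1}/Z_n=e^{O(\eta)}$. Since $F^{-1}(X_R)\subset X_R$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:weight}
dh_n\wedge d^ch_n\leq C_R\eta^2h_n^2\Omega_n,\qquad\pm dd^ch_n\leq C_R\eta h_n\Omega_n\qquad\text{on }X_R.
\end{equation}

\medskip
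\noindent{\bf Step 2: a mass bound.} We claim that there is $\eta_0>0$ such that for $\eta\leq\eta_0$,
\begin{equation}\label{eq:mass}
\int_{X_R}h_nS_n\wedge\Omega_n^p\leq C_RZ_n.
\end{equation}
For bounded $n$ this follows from the bound on the mass of $S_0$. Pulling back by a fixed iterate of $F$, we may assume that $R=1$. Let $V_n$ be the left hand side.

Fix $\ell\geq2$ and put $\psi=\psi_1+\cdots+\psi_\ell$. Let $M=C_1d_+^\ell$, where $C_1$ is independent of $\ell$ and so large that $M\geq\ell$ and $\abs\psi\leq M/8$ on $X_1$. Put
$$u=\max\big(\psi/M,\ G^+-\tfrac12\big),\qquad\Omega'=(\Omega_n+\ell\omega_1)/M.$$
Then $dd^cu\geq-\ell\omega_1/M$. Moreover $u=\psi/M$ near $X_{1/4}$, and $u=G^+-\frac12$ near $X_1\setminus X_{2/3}$. On $F^{-\ell}(X_1)\subset X_{1/4}$ we have
$$(F^\ell)^*\Omega_{n+\ell}\leq(\ell+1)^2M(\Omega'+dd^cu),\qquad h_{n+\ell}\circ F^\ell\leq e^{C\eta\ell}h_n.$$
Since $M^p=C_1^pd^\ell$, we get
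$$V_{n+\ell}\leq C\ell^{2p}e^{C\eta\ell}\int_{X_{3/4}}h_nS_n\wedge(\Omega'+dd^cu)^p.$$
Replacing $u$ by $G^+$ changes the last integral by
$$\int_{X_{3/4}}\big(u-G^++\tfrac12\big)\,dd^ch_n\wedge S_n\wedge\sum_{i=0}^{p-1}(\Omega'+dd^cu)^i\wedge(\Omega'+dd^cG^+)^{p-1-i}.$$
This is $O(\eta V_n)$ by \eqref{eq:weight} and Lemma \ref{lem:cln}. Now expand $(\Omega'+dd^cG^+)^p$. The term $T^+$ contributes $Z_n$. Every other term contains a factor $\Omega'\leq(\ell+1)\Omega_n/M$, and is bounded by Lemma \ref{lem:cln}. Altogether
$$V_{n+\ell}\leq C\ell^{2p}e^{C\eta\ell}\big(Z_n+(\eta+\ell d_+^{-\ell})V_n\big),$$
with $C$ independent of $\ell$. Taking $\ell$ large and then $\eta_0$ small gives $V_{n+\ell}/Z_{n+\ell}\leq C'+\frac12V_n/Z_n$. This proves \eqref{eq:mass}.

\medskip
\noindent{\bf Step 3: passing to the limit.} It is enough to find an integer $L$ such that, with $\eta=1/L$, we have $Z_{n+L}\leq e^\gamma Z_n$ for all $j\geq L$ and all $n$. Suppose that for each $L$ this fails for some $j=j_L\geq L$ and $n=n_L$. For these values put
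$$R_i=\frac{h_iS_i}{Z_i},\qquad S^{(L)}=\frac1L\sum_{i=n}^{n+L-1}R_i.$$
Since $\log(Z_{i+1}/Z_i)=\eta\int\varphi_j\,R_i\wedge T_j^++O(\eta^2)$, we have
\begin{equation}\label{eq:tilt}
\int\varphi_j\,S^{(L)}\wedge T_j^+\geq\gamma-O(1/L).
\end{equation}

By \eqref{eq:mass}, a subsequence of $S^{(L)}$ converges to a positive current $S$, supported in $\pi^{-1}(K^-)\cap\set{H(x)v=0}$. By \eqref{eq:weight}, \eqref{eq:mass} and the Cauchy--Schwarz inequality, the exterior derivative of $R_i$ has local mass $O(\eta)$. So $S$ is closed. Locally $d^{-1}(F_j)_*R_i=e^{O(\eta)}R_{i+1}$, so $d^{-1}F_*S=S$.

Let $G'$ be a smooth psh function uniformly close to $G^+$ on a large ball. If we replace $T_j^+$ by $(dd^cG')^p$, the integral of a test function against $R_i\wedge T_j^+$ changes by $O(\sup|G_j^+-G'|)$. This follows from an integration by parts, Lemma \ref{lem:cln} and \eqref{eq:mass}. Hence the probability measures $S^{(L)}\wedge T_j^+$, whose supports lie in a fixed compact set, converge to $S\wedge T^+$. So $S$ is a state, and $s\chi(S)\geq\gamma$ by \eqref{eq:tilt}. This contradicts the hypothesis.
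\end{proof}

\subsection{The exponent of a state}\label{subs:state}
By a \emph{module} we mean a finite dimensional vector space $E$ over $\cc(x)$, with an additive bijection $\Phi$ such that $\Phi(av)=(a\circ f^{-1})\Phi(v)$. In a basis, $\Phi v=(Av)\circ f^{-1}$ with $A\in GL(\cc(x))$. Since $\log\norm{A^{\pm1}}\in L^1(\mu)$, a module has Lyapunov exponents, which do not depend on the basis. As usual for block triangular cocycles, the exponents of $E$ are those of a submodule $V$ together with those of $E/V$.

A polynomial cocycle makes $\cc(x)^m$ a module. Its submodules $E$ are the invariant algebraic subbundles $(E_x)$, defined for generic $x$.

\begin{defi}
Let $E$ be a module with top exponent $\chi$. A submodule is \emph{slow} if all its exponents are $<\chi$. We call $E$ \emph{quasi-irreducible} if $\chi$ is simple and $E$ has no nonzero slow submodule.
\end{defi}

\begin{prop}\label{prop:state}
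Let $(f,A)\in\mathcal C$, and let $E\subset\cc(x)^m$ be a quasi-irreducible submodule with top exponent $\chi$. If $S$ is a state such that $v\in E_x$ for $\mu_S$-a.e. $(x,[v])$, then $\chi(S)=\chi$.
\end{prop}

We need two lemmas. The first compares $\mu_S$ with a product measure. We denote by $\norm\cdot_\bb$ the mass of a current in a ball $\bb$.

\begin{lem}\label{lem:product}
Let $S$ be a state. There are a ball $\bb\subset\cc^k$, a constant $C$, and finite measures $\sigma$ on $\cc^k$ and $\hat\sigma$ on $X$, with the following property. Let $\alpha$, $\beta$ be smooth closed semipositive $(1,1)$-forms on $\cc^k$, $X$ respectively. Let $\kappa\geq0$ be continuous on $\cc^k\times X$, with $dd^c\kappa\geq-\alpha-\beta$. Then
$$\int\kappa(\pi y,y)\,d\mu_S(y)\leq C\Big(\int\kappa\,d(\sigma\otimes\hat\sigma)+\norm{T^+\wedge\alpha}_\bb+\norm{\pi_*(S\wedge\beta)}_\bb\Big).$$
\end{lem}

\begin{proof}
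Let $g_1$ be a smooth radial psh function on $\cc^k$, equal to $\log\abs\zeta$ for $\abs\zeta\geq1$. For $0<\tau<1$ put $g_\tau(\zeta)=g_1(\zeta/\tau)+\log\tau\leq g_1(\zeta)$. The forms $\Delta_\tau=(dd^cg_\tau)^k$ are probability measures supported in $\set{\abs\zeta\leq\tau}$. The form
$$U=(g_1-g_\tau)\sum_{i=0}^{k-1}(dd^cg_1)^i\wedge(dd^cg_\tau)^{k-1-i}$$
is positive, supported in the unit ball, and $dd^cU=\Delta_1-\Delta_\tau$. Its mass is bounded, because $\int U\wedge dd^c\abs\zeta^2=\int\abs\zeta^2(\Delta_1-\Delta_\tau)\leq1$.

Pull these forms back to $\cc^k\times X$ by $\zeta=x-\pi y$, and let $\mathbb T=T^+\otimes S$. The closures of $K^+$ and $K^-$ are disjoint at infinity. So the part of the support of $\mathbb T$ where $\abs\zeta\leq1$ lies over $\bb_0\times\bb_0$ for some ball $\bb_0$. By Stokes' Theorem,
\begin{equation}\label{eq:stokes}
\int\kappa\,\mathbb T\wedge\Delta_\tau\leq\int\kappa\,\mathbb T\wedge\Delta_1+\int(\alpha+\beta)\wedge\mathbb T\wedge U.
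\end{equation}
The left hand side is an average of integrals against the measures $S\wedge(dd^cG^+(\pi\cdot+\zeta))^p$ with $\abs\zeta\leq\tau$. Since $G^+$ is continuous, it tends to $\int\kappa(\pi y,y)d\mu_S$ as $\tau\to0$. Also $\mathbb T\wedge\Delta_1\leq C\sigma\otimes\hat\sigma$, where $\sigma$ and $\hat\sigma$ are the trace measures of $T^+$ and $S$ over $\bb_0$.

The $\beta$-term in \eqref{eq:stokes} equals $\int(T^+\otimes R)\wedge U$, where $R=\pi_*(S\wedge\beta)$. Choose $b$ so that $G''=\abs x^2-b$ is negative on $\overline{\bb_0}$. Then $G'=\max(G^+,G'')$ equals $G^+$ near $\overline{\bb_0}$, and equals $G''$ outside a compact subset of some ball $\bb_1$. Put $Q=\sum_{i<p}(dd^cG')^i\wedge(dd^cG'')^{p-1-i}$. The $\beta$-term is at most
$$\int_{x\in\bb_1}((dd^cG')^p\otimes R)\wedge U=\int_{x\in\bb_1}((dd^cG'')^p\otimes R)\wedge U+\int(G'-G'')(Q\otimes R)\wedge(\Delta_1-\Delta_\tau).$$
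For a large enough ball $\bb$, the first integral on the right is $O(\norm R_\bb)$, because $G''$ is smooth and $U$ has bounded mass. The second is a difference of two averages over $\zeta$ of $\int((G'-G'')Q)(\cdot+\zeta)\wedge R$. It is $O(\norm R_\bb)$ by the Chern--Levine--Nirenberg inequality.

Since $\pi_*S=T^-$, the $\alpha$-term equals $\int((T^+\wedge\alpha)\otimes T^-)\wedge U$. It is estimated in the same way.
\end{proof}

On projective spaces we use the distance $\dist([a],[b])=\arccos\abs{\langle a,b\rangle}$, where $a,b$ are unit vectors. The next lemma is the balancing argument of \cite{bly}.

\begin{lem}\label{lem:balance}
Let $\nu$ be a probability measure on $\pp^{r-1}$ which charges no hyperplane. There is $g\in GL_r(\cc)$ such that $\int\cos^2\dist(a,\cdot)\,d(g_*\nu)=1/r$ for every $a\in\pp^{r-1}$. Hence every ball of radius $1/2$ has $g_*\nu$-measure at most $2/r$, even if it is centered in a larger projective space.
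\end{lem}

\begin{proof}
Consider $\xi\mapsto\int\log(|e^\xi v|/\abs v)\,d\nu([v])$ on traceless Hermitian matrices. It is convex along each ray from $0$, with asymptotic slope the largest eigenvalue of $\xi$, which is positive. So it is proper and has a minimum. At the minimum $g=e^\xi$, differentiation shows that $\int vv^*/\abs v^2\,d(g_*\nu)$ is a scalar matrix. Its trace is $1$. The last assertion holds because $\cos^2(1/2)>1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:state}]
Let $E'_x\subset E_x$ be the Oseledets hyperplane of vectors with growth rate $<\chi$. Let $\nu_0$ be the restriction of $\mu_S$ to the invariant set $\set{v\in E'_x}$. If $\nu_0=0$, then $\chi(S)=\chi$ by Birkhoff's Theorem. We assume that $\nu_0\neq0$ and seek a contradiction.

\medskip
\noindent{\bf Step 1: an invariant variety.} Let $Y\subset X$ be an irreducible algebraic subvariety of minimal dimension with $\nu_0(Y)>0$, and put $\nu=\nu_0|_Y$. Then $\nu$ charges no proper subvariety of $Y$. Since $\pi_*\nu\leq\mu$, $Y$ dominates $\cc^k$. Write $\dim Y=k+e$. By minimality, the generic fiber $Y_x$ lies in $\pp(E_x)$. The varieties $F^i(Y)$ have the same $\nu_0$-measure, and distinct ones meet in null sets. So $F^r(Y)=Y$ and $F^r_*\nu=\nu$ for some $r\geq1$.

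We claim that $Y_x$ is irreducible for generic $x$. Let $Y'\to\cc^k$ be the normalization of $\cc^k$ in the algebraic closure of $\cc(x)$ in $\cc(Y)$. This is a finite map, and $f^r$ lifts to $Y'$. If the branch divisor were not empty, its reduced equation would satisfy $P\circ f^r=cP$. As $\mu$ is mixing, $P$ would be constant $\mu$-a.e., and $\mu$ would charge a hypersurface. So the branch divisor is empty, and $Y'\to\cc^k$ is unramified by purity of the branch locus. Since $\cc^k$ is simply connected, it is an isomorphism. This proves the claim.

The spans $V_x\subset E_x$ of the fibers $Y_x$ define a $\Phi^r$-invariant subspace $V\neq0$ of $E$. The set $\set{x:V_x\subset E'_x}$ is $f^r$-invariant. If it had full measure, $V+\Phi V+\cdots+\Phi^{r-1}V$ would be a slow submodule. So it has measure zero, and $Y_x\not\subset\pp(E'_x)$ for $\mu$-a.e. $x$.

\medskip
\noindent{\bf Step 2: approximation by hypersurfaces.} Let $\xi$ be a random unit linear form on $\cc^m$, and put $s_n(x)=\xi A^n(x)$. For given $x$ and $n$, the probability that $\norm{s_n(x)|_{E_x}}<\frac1n\norm{A^n(x)|_{E_x}}$ is $O(n^{-2})$. By the Borel--Cantelli Lemma and Fubini's Theorem, we can fix $\xi$ so that $\frac1n\log\norm{s_n(x)|_{E_x}}\to\chi$ for a.e. $x$. Then the hyperplanes $E_x\cap\ker s_n(x)$ converge to $E'_x$.

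For $\nu$-a.e. $(x,[v])$, the point $[v]$ lies in $\pp(E'_x)$. By Step 1, there is a holomorphic disk in $Y_x$ through $[v]$ which is not contained in $\pp(E'_x)$. Hence for large $n$
$$Y_n=Y\cap\set{s_n(x)v=0}$$
is a hypersurface of $Y$, and by Hurwitz' Theorem
\begin{equation}\label{eq:close}
\dist\big([v],(Y_n)_x\big)\to0\quad\text{for $\nu$-a.e. }(x,[v]).
\end{equation}
We will show that the $Y_n$ are too small for this to hold.

\medskip
\noindent{\bf Step 3: two embeddings.} We choose, in this order, a small $\e>0$ and large integers $N$, $t$, $n$, $l$. The constants $C$ below depend on none of them.

Let $\Psi$ be the embedding of $\pp^k\times\pp^{m-1}$ given by a basis of the forms of bidegree $(N,N)$. The restrictions of these forms to $Y$ span a space of dimension at least $N^{k+e}/(k+e)!$. By Lemma \ref{lem:balance}, we can choose the basis so that balls of radius $1/2$ have $\Psi_*\nu$-measure at most $CN^{-k-e}$.

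Choose a multiple $t$ of $r$ with $N/\e\leq d_+^t\leq d_+^rN/\e$. By \eqref{eq:close}, we can then choose $n$ with the following property: for $y$ in a set $Y^*$ with $\nu(Y^*)\geq\frac34\nu(Y)$, there is $y'\in Y_n$ such that $\pi y'=\pi y$ and $\dist(\Psi y,\Psi y')<1/16$.

Finally put $D=\lfloor\e d_-^l\rfloor$. Let $\Theta$ be an embedding of $\pp^k$ by a basis of the forms of degree $D$, chosen so that balls of radius $1/2$ have $\Theta_*\mu$-measure at most $CD^{-k}$. Put
$$\tilde\Theta=\Theta\circ f^l,\qquad\tilde\Psi=\Psi\circ F^{-t},\qquad J(x,y)=\tilde\Theta(x)\otimes\tilde\Psi(y).$$
By invariance of $\mu$ and $\nu$, the bounds on the measures of balls also hold for $\tilde\Theta$ and $\tilde\Psi$.

Let $\alpha=\tilde\Theta^*\omega_{\rm FS}$ and $\beta=\tilde\Psi^*\omega_{\rm FS}$. By Lemma \ref{lem:state}, the mass of $R=\pi_*(S\wedge\Psi^*\omega_{\rm FS})$ can be bounded in cohomology. It is at most $CN$, whatever the basis defining $\Psi$. We have $\pi_*(S\wedge\beta)=d^{-t}f^t_*R$. The sets $f^{-t}(\bb\cap K^-)$ stay in a fixed ball, and $\rho\circ f^t=O(d_+^t)$ on a larger one. So the Chern--Levine--Nirenberg inequality gives $\norm{f^t_*R}_\bb\leq CNd_+^{t(p-1)}$. Arguing symmetrically for $\alpha$, we get
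\begin{equation}\label{eq:small}
\norm{\pi_*(S\wedge\beta)}_\bb\leq CNd_+^{-t}\leq C\e,\qquad\norm{T^+\wedge\alpha}_\bb\leq CDd_-^{-l}\leq C\e.
\end{equation}

\medskip
\noindent{\bf Step 4: a volume estimate.} Let $\mathcal Z$ be the closure of $\set{J(\pi y,y):y\in F^t(Y_n)}$. It is a projective variety of pure dimension $k+e-1$. We claim that for large $l$,
\begin{equation}\label{eq:volume}
\vol(\mathcal Z)\leq C\e^{-k}D^kN^{k+e-1}.
\end{equation}
Put $L=l+t\geq n$, and embed $Y$ in $(\pp^k)^{L+1}\times\pp^{m-1}$ by $(x,fx,\ldots,f^Lx,[v])$. The equation $s_n(x)v=0$ has degree $\leq\delta$ in each of the first $n$ factors, and degree $1$ in the last. By B\'ezout's Theorem,
$$\vol(\mathcal Z)\leq C\int_Y\Big(\omega_1+\delta\sum_{i<n}dd^c(\rho\circ f^i)\Big)\wedge\big(N\omega_1+dd^c(D\rho\circ f^L+N\rho)\big)^{k+e-1}.$$
By \eqref{eq:green}, $\rho\circ f^i\leq d_+^iG^++d_-^{-i}G^-+O(1)$. Apply \eqref{eq:comparison} to the currents $\pi_*([Y]\wedge\omega_1^i)$. With $\theta^\pm=dd^cG^\pm$ and $a=Dd_+^L+N$, the last integral is at most
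$$\int_Y\big(\omega_1+\delta d_+^n\theta^++2\delta\theta^-\big)\wedge\big(N\omega_1+a\theta^++(N+1)\theta^-\big)^{k+e-1}.$$
Each monomial in $\omega_1,\theta^+,\theta^-$ has finite integral on $Y$, again by \eqref{eq:comparison}. Those containing $(\theta^+)^{p+1}$ vanish by \eqref{eq:nilpotent}. So this is a polynomial of degree $\leq p$ in $a$, with coefficients independent of $l$, and the coefficient of $a^p$ is at most $CN^{q+e-1}$. For large $l$,
$$a^p\leq CD^pd^ld^t\leq CD^p(D/\e)^q(N/\e)^p.$$
Since $a\to\infty$ with $l$, \eqref{eq:volume} follows.

\medskip
\noindent{\bf Step 5: counting.} For $y\in Y$ put
$$U_y=\{x':\dist(\tilde\Theta x',\tilde\Theta\pi y)<1/2\},\qquad\hat U_y=\{y':\dist(\tilde\Psi y',\tilde\Psi y)<1/2\}.$$
Let $\sigma,\hat\sigma$ be as in Lemma \ref{lem:product}. By Fubini's Theorem and Step 3, $\int\sigma(U_y)d\nu\leq CD^{-k}$ and $\int\hat\sigma(\hat U_y)d\nu\leq CN^{-k-e}$. So there is a set $\mathcal G\subset F^t(Y^*)$ with $\nu(\mathcal G)\geq\frac12\nu(Y)$, on which
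$$\sigma(U_y)\,\hat\sigma(\hat U_y)\leq CD^{-k}N^{-k-e}.$$

Choose a maximal $1/4$-separated family of points $\zeta_i=J(\pi y_i,y_i)$ with $y_i\in\mathcal G$. Each $\zeta_i$ is within $1/16$ of a point of $\mathcal Z$, and the balls of radius $1/16$ around these points of $\mathcal Z$ are disjoint. By Lelong's inequality, each of them contains a volume of $\mathcal Z$ which is bounded below independently of the ambient dimension. So there are at most $C\vol(\mathcal Z)$ points $\zeta_i$. Put
$$\kappa=\max\Big(0,\ \max_i\log\frac{\cos\dist(J,\zeta_i)}{\cos(1/2)}\Big).$$
Then $\kappa$ is continuous, $0\leq\kappa\leq1$ and $dd^c\kappa\geq-\alpha-\beta$. It vanishes outside $\bigcup_iU_{y_i}\times\hat U_{y_i}$. For $y\in\mathcal G$ we have $\kappa(\pi y,y)\geq c_0:=\log(\cos(1/4)/\cos(1/2))>0$. Lemma \ref{lem:product}, \eqref{eq:small} and \eqref{eq:volume} now give
$$\tfrac12c_0\,\nu(Y)\leq C\e^{-k}N^{-1}+C\e.$$
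This is false if $\e$ is small and $N$ is then taken large.
\end{proof}

\subsection{Change of lattice}\label{subs:lattice}
The aim of this paragraph is to reduce to the case of a quasi-irreducible limit.

\begin{prop}\label{prop:lattice}
Let $(f_j,A_j)\to(f,A)$ in $\mathcal C$, and assume that $\chi=\chi_1(f,A)$ is simple. After passing to a subsequence, there are polynomial cocycles $(f_j,\tilde A_j)\to(f,\tilde A)$ of some rank $m'$, and polynomial matrices $B_j\to B$ and $H_j\to H$, all of bounded degree, such that:
\begin{itemize}
\item[-] $\tilde A_jB_j=(B_j\circ f_j)A_j$, $H_jB_j=0$, and $B\not\equiv0$;
\item[-] $\ker H\subset\cc(x)^{m'}$ is a quasi-irreducible submodule for $\tilde A$, with top exponent $\chi$.
\end{itemize}
\end{prop}

We treat the sequence as a single cocycle over a valued field. Fix a nonprincipal ultrafilter on $\mathbb N$. Let $\ff$ be the field of complex sequences, modulo equality along the ultrafilter. The classes of bounded sequences form a valuation ring $\oo$. Its residue map $\oo\to\cc$ is the limit along the ultrafilter. We write the valuation multiplicatively as $\val\cdot$, with values in the ordered group $\ff^*/\oo^*$ together with $0$.

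For a polynomial or a matrix, let $\val\cdot$ be the maximum over the coefficients. By Gauss' Lemma this extends to a valuation on $\ff(x)$. Its ring $\rr$ has residue field $\cc(x)$, and we denote reduction by a bar. Clearing denominators and using Gaussian elimination with largest pivots gives the following fact.

\begin{itemize}
\item[$(*)$] If $U$ is an $\ff$-subspace of $\ff(x)^m$ of finite dimension $n$, then $U\cap\rr^m$ has an $\oo$-basis of $n$ elements whose reductions are linearly independent over $\cc$.
\end{itemize}

The sequences $(f_j)$ and $(A_j)$ define an automorphism $\bff$ and a matrix $\bfa$. These and their inverses are polynomial with coefficients in $\oo$, and they reduce to $f$ and $A$. In particular, composition with $\bff$ preserves $\val\cdot$.

We say that a rational function has degree $\leq M$ if it is a quotient of two polynomials of degree $\leq M$.

\begin{lem}\label{lem:degree}
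For each $\ell\geq1$ there is $C_\ell$ with the following property. Let $\phi_+,\phi_-\in\rr$ be such that $\phi_\pm\circ\bff^{\pm\ell}$ have degree $\leq M$. Then there is $\phi\in\ff(x)$ with
$$\val{\phi-\phi_+}\leq\val{\phi_+-\phi_-},\qquad\deg\phi\leq2kM(d_+^{-\ell}+d_-^{-\ell})+C_\ell.$$
\end{lem}

\begin{proof}
We start with a dimension count over $\cc$. Put $Z=z\circ f^\ell$ and $W=w\circ f^{-\ell}$. The map $(Z,W)\circ f^\ell=(z\circ f^{2\ell},w)$ is proper by \eqref{eq:proper}, so $(Z,W):\cc^k\to\cc^k$ is finite. Let $e_1,\ldots,e_n\in\cc[x]$ be a basis of $\cc(x)$ over $\cc(Z,W)$. For $P\in\cc[x]$ put
$$\deg_+P=\deg_z(P\circ f^\ell),\qquad\deg_-P=\deg_w(P\circ f^{-\ell}).$$
The trace $\tr P$, which is the sum of $P$ over the fibers of $(Z,W)$, is a polynomial in $(Z,W)$. By \eqref{eq:proper}, its degree in $Z$ is at most $d_+^{-2\ell}\deg_+P$, and its degree in $W$ is at most $d_-^{-2\ell}\deg_-P$. The map $P\mapsto(\tr(Pe_i))_i$ is injective. So if $c_\ell$ bounds all the $\deg_\pm e_i$, then for all integers $a,b\geq0$,
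\begin{equation}\label{eq:dimension}
\dim\set{P:\ \deg_+P\leq ad_+^{2\ell}-c_\ell,\ \deg_-P\leq bd_-^{2\ell}-c_\ell}\leq n\tbinom{a+p}p\tbinom{b+q}q.
\end{equation}
We take $c_\ell\geq1$ so large that it also bounds the degrees of the $e_i\circ\bff^{\pm\ell}$.

Put $a_0=\lceil(M+2c_\ell)d_+^{-2\ell}\rceil$, $b_0=\lceil(M+2c_\ell)d_-^{-2\ell}\rceil$, $a=2ka_0$ and $b=2kb_0$. Let $U\subset\ff[x]$ be the space of sums
$$\sum_iR_i(z\circ\bff^\ell,w\circ\bff^{-\ell})\,e_i,$$
where the $R_i$ have degree $\leq a$ in the first group of variables and $\leq b$ in the second. The obvious generators of $U$ have independent reductions, so $\dim U=n\binom{a+p}p\binom{b+q}q$. The elements of $U$ have degree at most $ad_+^\ell+bd_-^\ell+\max\deg e_i$, which is a bound of the required form. So it suffices to find $P,Q\in U$ with $Q\neq0$ and
$$\val{P-Q\phi_+}\leq\val Q\val{\phi_+-\phi_-}.$$

Suppose that there are none. Then the sum $U+\phi_+U$ is direct. By $(*)$, the reductions of its elements of valuation $\leq1$ form a space $U'\subset\cc(x)$ of dimension $2\dim U$. If $\psi=P-Q\phi_+$ is such an element, then $\val Q\val{\phi_+-\phi_-}<1$. Hence $P-Q\phi_-$ has the same reduction $\bar\psi$.

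Write $\phi_\pm=P_\pm/Q_\pm$, where $\val{Q_\pm}=1$ and $P_\pm\circ\bff^{\pm\ell}$, $Q_\pm\circ\bff^{\pm\ell}$ are polynomials of degree $\leq M$. Then $\bar Q_\pm\bar\psi$ is the reduction of $PQ_\pm-QP_\pm$. So it is a polynomial, and
$$\deg_+(\bar Q_+\bar\psi)\leq ad_+^{2\ell}+M+c_\ell,\qquad\deg_-(\bar Q_-\bar\psi)\leq bd_-^{2\ell}+M+c_\ell.$$
Let $g=\gcd(\bar Q_+,\bar Q_-)$. Then $g\bar\psi$ is a polynomial which divides both $\bar Q_+\bar\psi$ and $\bar Q_-\bar\psi$, so it satisfies both bounds. Applying \eqref{eq:dimension} to $gU'$ gives
$$2\tbinom{a+p}p\tbinom{b+q}q\leq\tbinom{a+a_0+p}p\tbinom{b+b_0+q}q\leq\big(1+\tfrac1{2k}\big)^k\tbinom{a+p}p\tbinom{b+q}q.$$
This is impossible, since $(1+\frac1{2k})^k<2$.
\end{proof}

Now consider a block matrix $\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\in GL(\rr)$ with $\val c<1$, viewed as a cocycle over $\bff$. It acts on the graphs of matrices $\Xi$ with $\val\Xi<1$ by
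$$\mathcal T(\Xi)=\big((c+e\Xi)(a+b\Xi)^{-1}\big)\circ\bff^{-1}.$$
The map $\mathcal T$ is $1$-Lipschitz on $\set{\val\Xi<1}$, and so is its inverse, which has the same form. So $\mathcal T$ is an isometry. The \emph{defect} $\epsilon(\Xi)=\val{\mathcal T\Xi-\Xi}$ measures how far the graph of $\Xi$ is from being invariant.

\begin{lem}\label{lem:minimum}
Assume that there is no nonzero morphism from the module defined by $\bar a$ to the module defined by $\bar e$. Then $\epsilon$ attains a minimum on $\set{\val\Xi<1}$.
\end{lem}

\begin{proof}
Suppose that the entries of $\Xi$ have degree $\leq N$. Then those of $(\mathcal T^{\pm\ell}\Xi)\circ\bff^{\pm\ell}$ have degree $\leq C_0N+C'_\ell$, where $C_0$ depends only on the size of the matrices. Moreover $\val{\mathcal T^{\pm\ell}\Xi-\Xi}\leq\epsilon(\Xi)$. Fix $\ell$ with $2kC_0(d_+^{-\ell}+d_-^{-\ell})\leq1/2$, and apply Lemma \ref{lem:degree} to each entry. We obtain $\Xi'$ of degree $\leq N/2+C$ with $\val{\Xi'-\Xi}\leq\epsilon(\Xi)$, and therefore $\epsilon(\Xi')\leq\epsilon(\Xi)$. Repeating this, we see that it is enough to minimize $\epsilon$ over matrices of degree at most some fixed $N_0$.

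We may assume that $c\neq0$, and consider only those $\Xi$ with $\epsilon(\Xi)\leq\epsilon(0)=\val c$. These satisfy $\val\Xi\leq\val c$. Indeed otherwise, taking $t\in\ff$ with $\val t=\val\Xi$, the reduction $\Xi_0$ of $\Xi/t$ would be a nonzero solution of $\bar e\,\Xi_0=(\Xi_0\circ f)\bar a$.

Choose positive numbers $t_j\to0$ whose class has valuation larger than $\val c$. Write $\Xi=P/Q$, where $P$ is a polynomial matrix and $Q$ a polynomial, both of degree at most a fixed $N_1$. Every $\Xi$ under consideration has representatives $(P_j,Q_j)$ whose Euclidean coefficient norms satisfy
$$\norm{Q_j}=1,\qquad\norm{P_j}\leq t_j.$$
Conversely every such sequence defines a matrix with $\val\Xi<1$. After clearing denominators, which have valuation $1$, we have $\epsilon(P/Q)=\val{\mathcal E(P,Q)}$. Here $\mathcal E=(\mathcal E_j)$ is a fixed polynomial map over $\ff$ in the coefficients of $P$ and $Q$, with values in some $\ff^n$. For each $j$, minimize $\norm{\mathcal E_j(P_j,Q_j)}$ on the compact set above. The resulting sequence minimizes $\epsilon$.
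\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lattice}]
Let $\Phi v=(\bfa v)\circ\bff^{-1}$ on $\ff(x)^m$. By a \emph{lattice} we mean the $\rr$-span $\mathcal L$ of a basis of an $\ff(x)$-vector space. If $\Phi\mathcal L=\mathcal L$, the reduction $\bar{\mathcal L}$ is a module.

\medskip
\noindent{\bf Step 1: a good lattice.} Consider pairs $(\iota,\mathcal L)$, where $\iota$ is a $\Phi$-equivariant quotient map of $\ff(x)^m$, and $\mathcal L$ is an invariant lattice in the quotient, such that:
\begin{itemize}
\item[-] $\chi$ is the top exponent of $\bar{\mathcal L}$, and is simple;
\item[-] $\iota(\rr^m)\subset\mathcal L$, and the induced map $\cc(x)^m\to\bar{\mathcal L}$ has slow kernel. In particular this map is nonzero.
\end{itemize}
The pair $(\mathrm{id},\rr^m)$ is one of them. We claim that there is one with $\bar{\mathcal L}$ quasi-irreducible.

Sums, quotients and extensions of modules with exponents $<\chi$ have exponents $<\chi$. So $\bar{\mathcal L}$ has a largest slow submodule $V$, the quotient $\bar{\mathcal L}/V$ is quasi-irreducible, and every morphism $V\to\bar{\mathcal L}/V$ is zero. Suppose that $r=\dim V>0$. It is enough to find a pair with smaller $r$.

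Choose a basis of $\mathcal L$ whose first $r$ vectors reduce to a basis of $V$. The matrix $\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ of $\Phi$ satisfies the hypotheses of Lemma \ref{lem:minimum}. Move the first $r$ vectors onto a graph of minimal defect. Then the minimal defect is $\val c$.

If $c=0$, we divide by the span of these $r$ vectors. The new reduction is $\bar{\mathcal L}/V$, and we are done.

If $c\neq0$, take $t\in\ff$ with $\val t=\val c$, and divide the first $r$ basis vectors by $t$. This gives a lattice $\mathcal L'\supset\mathcal L$ in which $\Phi$ has matrix $\left(\begin{smallmatrix}a&tb\\c/t&e\end{smallmatrix}\right)$. So $\mathcal L'$ is invariant, the map $\bar{\mathcal L}\to\bar{\mathcal L}'$ has kernel $V$, and there is an exact sequence
$$0\to\bar{\mathcal L}/V\to\bar{\mathcal L}'\to V\to0.$$
Thus $(\iota,\mathcal L')$ is again a pair as above. The largest slow submodule of $\bar{\mathcal L}'$ meets $\bar{\mathcal L}/V$ trivially, so its dimension is at most $r$. If it were $r$, this submodule would be the graph of some $\bar\Xi$ with $\val\Xi\leq1$ and $\overline{c/t}+\bar e\bar\Xi=(\bar\Xi\circ f)\bar a$. Then $\epsilon(t\Xi)<\val t$, contrary to minimality. This proves the claim.

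\medskip
\noindent{\bf Step 2: a polynomial model.} Fix a pair with $\bar{\mathcal L}$ quasi-irreducible. Let $\mathcal M$ be the $\oo[x]$-module of row vectors $\xi\in\ff[x]^m$ which vanish on $\ker\iota$ and map $\mathcal L$ to $\rr$. Then $\mathcal M\subset\oo[x]^m$, it spans the dual lattice of $\mathcal L$ over $\rr$, and $\xi\mapsto(\xi\circ\bff)\bfa$ is a bijection of $\mathcal M$.

The module $\mathcal M$ is finitely generated. Indeed, evaluate its elements on polynomial vectors whose images form a basis of $\mathcal L$. This identifies $\mathcal M$ with $\mathcal N\cap\oo[x]^{m_0}$, where $\mathcal N$ is an $\ff[x]$-submodule of $\ff[x]^{m_0}$. Let $\mathcal M_n$ be the part of degree $\leq n$. By $(*)$ it is a finite free $\oo$-module, and $\mathcal M_n\otimes\cc$ is isomorphic to its reduction $\bar{\mathcal M}_n\subset\cc[x]^{m_0}$. The graded module $\bigoplus_n\tau^n\bar{\mathcal M}_n$ is finitely generated over the Noetherian ring $\cc[\tau,\tau x]$. By Nakayama's Lemma in each degree, lifts of its homogeneous generators generate $\mathcal M$.

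Let $\mathbf B_0$ be a matrix whose rows generate $\mathcal M$. There are square matrices $A'$, $A''$ over $\oo[x]$ with
$$(\mathbf B_0\circ\bff)\bfa=A'\mathbf B_0,\qquad\mathbf B_0\bfa^{-1}=A''(\mathbf B_0\circ\bff).$$
In particular $A''A'\mathbf B_0=\mathbf B_0$. Put
$$\tilde{\bfa}=\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}1&-A''\\0&1\end{pmatrix}\begin{pmatrix}1&0\\A'&1\end{pmatrix},\qquad\mathbf B=\begin{pmatrix}\mathbf B_0\\0\end{pmatrix}.$$
Then $\det\tilde{\bfa}=\pm1$ and $\tilde{\bfa}\mathbf B=(\mathbf B\circ\bff)\bfa$. Let $m'$ be the size of $\tilde{\bfa}$.

Since the rows of $\mathbf B$ span the dual lattice, $\mathbf B$ embeds $\mathcal L$ equivariantly as a direct summand of $\rr^{m'}$. Let $\mathbf H$ be a projection of $\rr^{m'}$ with this kernel, multiplied by a polynomial of valuation $1$ so that its entries lie in $\oo[x]$. Then $\mathbf H\mathbf B=0$, and the kernel of $\bar{\mathbf H}$ is isomorphic to $\bar{\mathcal L}$. Also $\bar{\mathbf B}\neq0$, because $\cc(x)^m\to\bar{\mathcal L}$ is nonzero.

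Only finitely many coefficients and identities are involved. So we may choose representatives $\tilde A_j$, $B_j$, $H_j$, and a subsequence along which the identities hold and the coefficients converge to their reductions.
\end{proof}

\subsection{Conclusion}
We now prove assertion \emph{iii} of Theorem \ref{thm:cocycle}. Let $(f_j,A_j)\to(f,A)$ in $\mathcal C$, and put $\chi=\chi_1(f,A)$. It is enough to prove the estimate, with uniform constants, along a subsequence. Indeed, if \emph{iii} failed at $(f,A)$, we could choose $(f_j,A_j)$ violating it with $C=j$ and $c=1/j$.

For the upper deviations, apply Proposition \ref{prop:ld} with $s=1$, $H_j=0$, $\gamma=\chi+\e/2$, and $v_j$ each of the standard basis vectors in turn. The hypothesis holds by Lemma \ref{lem:state}. Markov's inequality gives
$$\mu_{f_j}\set{\norm{A_j^n}>e^{n(\chi+\e)}}\leq Ce^{-cn}.$$

For the lower deviations, let $r$ be the multiplicity of $\chi$. The top exponent $r\chi$ of $\wedge^rA$ is simple, and $\norm{A_j^n}^r\geq\norm{\wedge^rA_j^n}$. So we may assume that $\chi$ is simple, and apply Proposition \ref{prop:lattice}. Choose a constant vector $u$ with $Bu\not\equiv0$, and put $v_j=B_ju$. Then
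$$\tilde A_j^nv_j=(B_j\circ f_j^n)A_j^nu.$$
Hence $(H_j\circ f_j^n)\tilde A_j^nv_j=0$, and $|\tilde A_j^nv_j|\leq C\norm{A_j^n}$ on the support of $\mu_{f_j}$.

By Proposition \ref{prop:state}, every state of $(f,\tilde A)$ supported in $\set{H(x)v=0}$ has exponent $\chi$. So Proposition \ref{prop:ld} applies to $\tilde A_j$ with $s=-1$ and $\gamma=-\chi+\e/2$. For small $\eta$ it gives
$$\int\abs{v_j}^\eta\norm{A_j^n}^{-\eta}d\mu_{f_j}\leq Ce^{-\eta n(\chi-\e/2)}.$$
Since $v_j\to Bu\not\equiv0$, \eqref{eq:moderate} and the Cauchy--Schwarz inequality yield
$$\int\norm{A_j^n}^{-\eta/2}d\mu_{f_j}\leq Ce^{-\eta n(\chi-\e/2)/2}.$$
Therefore $\mu_{f_j}\set{\norm{A_j^n}<e^{n(\chi-\e)}}\leq Ce^{-\eta\e n/4}$. This proves Theorem \ref{thm:cocycle}, and with it Theorem \ref{thm:main}.\qed

\section{Multiple exponents}\label{sec:example}

We prove Theorem \ref{thm:example} by weakly coupling two copies of a horseshoe. The logarithmic singularity that appears is known in physics from the work of Derrida and Hilhorst \cite{dh} and Daido \cite{daido}. Sharp results for related products of random matrices are proved in \cite{gg,dss}. We give a direct proof of the lower bound that we need, and then transfer it to automorphisms by subharmonicity.

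\subsection{A product of random matrices}
Put $L_\e=\left(\begin{smallmatrix}1&\e\\\e&1\end{smallmatrix}\right)$. Let $a_1,a_2$ be independent and uniform in $\set{\pm6,\pm12}$. Let $\gamma(\e)$ be the top exponent of the product of independent copies of $M=L_\e\,\mathrm{diag}(a_1,a_2)$. Thus $\gamma(0)=\mathbb E\log\abs{a_1}$.

\begin{lem}\label{lem:random}
For small $\e>0$ we have $\gamma(\e)-\gamma(0)\geq c/\log(1/\e)$.
\end{lem}

\begin{proof}
Let $b=a_2/a_1$. Its modulus equals $1/2$, $1$, $2$ with probabilities $1/4$, $1/2$, $1/4$, and its sign is symmetric and independent of the modulus. For $u\in\cc$ put $g(u)=\log^2(R^2+\abs u^2)$. We claim that if $R$ is large, there is $c_1>0$ such that
\begin{equation}\label{eq:drift}
\mathbb E\,g(1+bu)-g(u)\geq c_1\quad\text{for all }u\in\cc.
\end{equation}
The left hand side equals
$$\tfrac14\big(g(2u)+g(u/2)-2g(u)\big)+\tfrac12\,\mathbb E\big(g(\abs bu+1)+g(\abs bu-1)-2g(\abs bu)\big).$$
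The second derivative of $g$ with respect to $\log\abs u$ is at least $8\abs u^4/(R^2+\abs u^2)^2$. So the first term is nonnegative, and it exceeds an absolute positive constant when $\abs u\geq R/8$. The second term is $O(R^{-2}\log R)$ everywhere. It is positive when $\abs u\leq R/8$, because $g$ is strictly convex on $\set{\abs u<R}$. This proves \eqref{eq:drift}. We fix such an $R$.

Let $T=\log(1/\e)$. For $v\in\cc^2$ put
$$U_1(v)=\log\abs{v_1}+\frac1{32T}\,g\Big(\frac{v_2}{\e v_1}\Big),$$
and define $U_2$ by exchanging the coordinates. Let $U=U_1$ where $\abs{v_2}\leq\abs{v_1}$, and $U=U_2$ elsewhere. Then $U(v)-\log\abs v$ is bounded. For $\abs u\leq3/\e$ and small $\e$, the derivative of $g$ with respect to $\log\abs u$ lies in $[0,16T]$. It follows that $U\geq U_1$ where $\abs{v_2}\leq3\abs{v_1}$.

Suppose that $\abs{v_2}\leq\abs{v_1}$, and put $u=v_2/(\e v_1)$. Then
$$Mv=a_1v_1\big(1+\e^2bu,\ \e(1+bu)\big),\qquad\abs{\e^2bu}\leq2\e.$$
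So $U(Mv)\geq U_1(Mv)$, and by \eqref{eq:drift}
$$\mathbb E\,U(Mv)-U(v)\geq\gamma(0)+\frac{c_1}{32T}-O(\e).$$
By symmetry this holds for all $v\neq0$. Iterating it proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}
Let $h(\zeta)=(\zeta^2-1)(\zeta^2-4)$. The values of $h'$ at the four roots are $\pm6$ and $\pm12$. For $z,w\in\cc^2$ put $P(z)=(h(z_1),h(z_2))$ and
$$f_{t,\e}(z,w)=\big(t^{-1}L_\e P(z)-w,\ z\big).$$
This is a regular automorphism of $\cc^4$, with $d_\pm=4$, $p=q=2$ and $d=16$. Its orbits correspond to the sequences $(z^{(n)})_{n\in\mathbb Z}$ in $\cc^2$ such that
$$L_\e P(z^{(n)})=t\big(z^{(n+1)}+z^{(n-1)}\big).$$

At $t=0$ the solutions are the elements of $\Sigma=(P^{-1}(0))^{\mathbb Z}$. By the Implicit Function Theorem in $\ell^\infty$, each of them has a holomorphic continuation to a fixed bidisk around $(t,\e)=(0,0)$. For $t\neq0$ this embeds the full shift on $16$ symbols in $\cc^4$. The image of the uniform Bernoulli measure has entropy $\log16$, so it is the maximal entropy measure.

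In the same way, the equations
$$M_n=L_\e DP(z^{(n)})-t^2M_{n-1}^{-1}$$
have a unique solution close to $(L_\e DP(z^{(n)}))_n$. It is shift equivariant, and holomorphic in $(t,\e)$ near $(0,0)$. The tangent planes $\set{(u,tM_{n-1}^{-1}u):u\in\cc^2}$ are invariant, and $Df_{t,\e}$ acts on them by $u\mapsto t^{-1}M_nu$. For small $t$ they are expanded, so they carry the two positive exponents. Hence
$$\chi_1(f_{t,\e})=\gamma(t,\e)-\log\abs t,$$
where $\gamma(t,\e)$ is the top exponent of the cocycle $(M_n)$ over the Bernoulli shift.

The function $\gamma(\cdot,\e)$ is subharmonic, including at $t=0$, as the decreasing limit of $2^{-n}\,\mathbb E\log\norm{M_{2^n}\cdots M_1}$. For $\e=0$ the $M_n$ are diagonal and their two entries have the same law, so $\gamma(\cdot,0)$ is harmonic. Finally $\gamma(0,\e)$ is the exponent $\gamma(\e)$ of Lemma \ref{lem:random}. For a fixed small $t_0$, the maximum principle gives
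$$\max_{\abs t=t_0}\big(\chi_1(f_{t,\e})-\chi_1(f_{t,0})\big)\geq\gamma(\e)-\gamma(0)\geq\frac c{\log(1/\e)}.$$
Since the circle $\set{\abs t=t_0}$ is compact, $\chi_1$ cannot be locally H\"older continuous.\qed

\end{document}
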